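\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}{Lemma}[section]
\newcommand{\R}{\mathbb R}
\newcommand{\DD}{\mathcal D}
\newcommand{\HH}{\mathcal H}
\newcommand{\FF}{\mathbf F}
\newcommand{\Ent}{\operatorname{Ent}}
\newcommand{\eps}{\varepsilon}
\newcommand{\vs}{\varsigma}
\newcommand{\la}{\lambda}
\newcommand{\na}{\nabla}
\newcommand{\step}[1]{\smallskip\noindent{\bf Step #1 --}}

\begin{document}
\title[Global solutions of the Keller-Segel system]{Global solutions of the Keller-Segel system in $\R^2$ form at most one bubble}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{abstract}
We classify the global solutions of the parabolic-parabolic Keller-Segel system with degradation in the plane, for arbitrary mass $M$ and without symmetry. Such a solution either spreads like the heat kernel, or splits into a heat kernel of mass $M-8\pi>0$ and exactly one bubble of mass $8\pi$. The bubble concentrates at a fixed point, and its height grows linearly in time with an explicit constant. When $M\ge16\pi$ we assume that the initial density is bounded below by a negative power of $1+|x|$. The proof rests on the gradient flow structure of the system.
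\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}
\subsection{The model}
We consider the parabolic-parabolic Keller-Segel system
\begin{equation}\label{ks}
\partial_tu=\Delta u-\na\cdot(u\na v),\qquad \tau\partial_tv=\Delta v-\alpha v+u,\qquad (t,x)\in(0,\infty)\times\R^2,
\end{equation}
with $\tau,\alpha>0$. Here $u$ is a density of cells, and $v$ is the concentration of an attractant which they secrete and which degrades at rate $\alpha$. The data are non-negative and satisfy
\[
u_0\in L^1((1+|x|^2)dx)\cap L^\infty,\qquad v_0\in L^1\cap H^1\cap W^{1,\infty}.
\]
The mass $M=\int u>0$ is conserved. It is the parameter $\chi$ of Blanchet, Carrillo, Kinderlehrer, Kowalczyk, Lauren\c cot and Lisini \cite{B6}, whose unknowns are $(u,v)/M$.

In the parabolic-elliptic model $\tau=\alpha=0$, the mass decides the fate of a solution. At $M=8\pi$ solutions concentrate in infinite time \cite{BCM,GM,D5}. Buseghin and Collot \cite{BC} recently proved that, for finite second moment, they all do so at the scale $(\log t)^{-1/2}$.

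For \eqref{ks}, solutions are global when $M<8\pi$ \cite{CC,M13,B6}; see \cite{M13,H1} for $M=8\pi$. Above $8\pi$ the mass no longer decides: some radial solutions blow up \cite{S,M20}, while solutions of large mass can be global \cite{BGK}. Bounded solutions behave like the heat kernel \cite{NSU}, but boundedness in the whole range $M<8\pi$ was obtained only recently, for radial data \cite{H2}. The authors of \cite{B6} stress how delicate the supercritical regime is, and suggest approaching it through the variational structure. We follow this suggestion to determine what a global solution of any mass can do.

\subsection{The gradient flow structure}
The system is the gradient flow, for the product of the Wasserstein and $L^2$ metrics \cite{B6}, of
\[
F=\int u\log u-\int uv+\frac12\int\left(|\na v|^2+\alpha v^2\right).
\]
With $z=ue^{-v}$ and $w=\log z$, the first equation reads $\partial_tu=\na\cdot(u\na w)$, and
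\begin{equation}\label{en}
F'=-D,\qquad D=\int u|\na w|^2+\tau\|\partial_tv\|_2^2 .
\end{equation}
Two families of functions describe the dynamics: the heat kernel $G_t=(4\pi t)^{-1}e^{-|x|^2/4t}$, and the bubbles of mass $8\pi$,
\[
b_{\la,\xi}(x)=\frac{8\la^2}{(\la^2+|x-\xi|^2)^2}.
\]

\subsection{Main results}
We use the assumption
\begin{equation}\label{H}
M<16\pi,\qquad\text{or}\qquad u_0(x)\ge c(1+|x|^2)^{-k}\ \text{ for some }c,k>0 .
\end{equation}

\begin{theorem}[Classification of global solutions]\label{main1}
Let $\tau,\alpha>0$, and let $(u,v)$ be a global solution of \eqref{ks} satisfying \eqref{H}. As $t\to\infty$, exactly one of the following holds.
\begin{itemize}
\item[(i)] Spreading: $\|u(t)-MG_t\|_1+t\|u(t)-MG_t\|_\infty\to0$.
\item[(ii)] One bubble: $M>8\pi$, and there are points $\xi(t)$ converging to some $\xi_\infty\in\R^2$ such that
\[
\|u(t)-b_{\la_*(t),\xi(t)}-(M-8\pi)G_t\|_1+t^{-1}\|u(t)-b_{\la_*(t),\xi(t)}\|_\infty\to0,
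\]
where, $\gamma$ being Euler's constant,
\[
\la_*(t)^2=\frac{e^{-4\gamma}(M-8\pi)}{2\pi\alpha^2t}.\qquad\text{In particular}\quad \frac{\|u(t)\|_\infty}{t}\to\frac{16\pi e^{4\gamma}\alpha^2}{M-8\pi}.
\]
\end{itemize}
\end{theorem}

Thus, however large the mass, two aggregates cannot survive for all time. Infinite time blow-up can occur at only one rate, which depends neither on $\tau$ nor on the shape of the data. It cannot occur at $M=8\pi$, in contrast with \cite{BCM,BC}. Assumption \eqref{H} is used only for the following result, and Theorem \ref{main1} holds for every global solution satisfying \eqref{logb}.

\begin{theorem}[Logarithmic decay of the energy]\label{main2}
Under the assumptions of Theorem \ref{main1},
\begin{equation}\label{logb}
F(t)\ge-C\log(2+t)\qquad\text{for all }t\ge0 .
\end{equation}
\end{theorem}

Two questions are not treated here. We do not know whether \eqref{H} can be dropped. Also, Theorem \ref{main1} is a rigidity statement: we do not construct solutions of type (ii), which one expects on the threshold between spreading and finite time blow-up.

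The proof faces three difficulties. The first is to describe states of given dissipation without symmetry. In Section \ref{static} we make quantitative the classical fact that the Schwarzian derivative attached to a solution of Liouville's equation is holomorphic (see for instance \cite{GJM}). This gives a version with rates of the quantisation of Brezis, Merle, Li and Shafrir \cite{BM,LS}.

The second is specific to $\tau>0$. A bubble of scale $\la$ feels a friction of order $\tau\log(1/\la)$, so very thin bubbles can stay close to each other while dissipating almost nothing. A thin bubble does dissipate if it is surrounded by cells. Section \ref{lower} therefore proves almost optimal lower bounds on $u$, by adapting methods of Nash, Moser, and Davies and Simon \cite{N,Mo,DS}, together with coupled functionals as in \cite{W10}. Playing the energy against its dissipation is Winkler's idea \cite{W13}; a radial logarithmic version is in \cite{MLL}.

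The third is that a bubble is unstable, so that it might leave its scale $\la_*$ during short time intervals. In Section \ref{conv} we first show that bubbles cannot escape their mutual attraction, which leaves only one. We then exclude these excursions by measuring the energy relative to a suitable solution of the heat equation.

\section{Preliminaries}
\subsection{Notation and standard facts}
Replacing $(u,v)$ by $(u/\alpha,v)(t/\alpha,x/\sqrt\alpha)$, we take $\alpha=1$. We write $B_r=B(0,r)$, and $X\lesssim Y$ for $X\le CY$. An exponent $a-$ stands for $a-\eps$, where $\eps>0$ is arbitrary and the constant depends on $\eps$. For large times, $X\preceq Y$ means $|X|\le C_\eps t^\eps Y$ for every $\eps>0$. Constants depend only on $M$ and $\tau$ in Section \ref{static}, and also on the solution afterwards.

The usual fixed point argument (see \cite{CEM,H1}) gives a unique maximal solution. For $t>0$ it is smooth and positive, lies in every $H^k$, and satisfies \eqref{en}. The norms of $\na e^{t\Delta}$ from $L^{12/11}$ to $L^{3/2}$ and from $L^{3/2}$ to $L^4$ are integrable at $t=0$. Hence a bound on $M$, $\|u\|_{3/2}$ and $\|\na v\|_4$ at one time gives bounds on $u$, $\na v$ and their derivatives inside a subsequent interval of fixed length, uniformly in $\alpha\in[0,1]$. Duhamel's formula gives
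\begin{equation}\label{vb}
\|v(t)\|_s\le Cs\quad(1\le s<\infty),\qquad \|\na v(t)\|_{3/2}\le C\quad(t\ge1).
\end{equation}
The second moment $I=\int|x|^2u$ satisfies $|I'|\le2\sqrt{ID}$, so
\begin{equation}\label{mom}
\sqrt{I(t)}\le\sqrt{I(s)}+\Big((t-s)\int_s^tD\Big)^{1/2}\qquad(s\le t).
\end{equation}

\subsection{The potential of a bubble}
The kernel of $(1-\Delta)^{-1}$ is $K=\frac1{2\pi}(\log\frac2{|x|}-\gamma)+k$, where $|k|\lesssim|x|^{2-}$ and $\na k$ is bounded and H\"older continuous of every order less than $1$. Let $\la\le1$, $b=b_{\la,\xi}$, $V=V_{\la,\xi}=K*b$ and $d=(\la^2+|x-\xi|^2)^{1/2}$. The Newtonian potential of $b$ is $-4\log d$. Therefore, with $R=k*b$,
\begin{equation}\label{V1}
\vs e^V=be^R,\qquad \vs=\vs(\la):=\tfrac12e^{4\gamma}\la^2,\qquad |R|\lesssim d^{2-},\qquad|\la\partial_\la R|\lesssim\la^{2-}.
\end{equation}
For the last bound write $\la\partial_\la b=-\na\cdot((x-\xi)b)$ and use $\int(x-\xi)b=0$. For $|x-\xi|\ge c>0$ and $1<s\le2$ we also have
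\begin{equation}\label{V2}
V+|\na V|\lesssim e^{-|x-\xi|}+\la^2|x-\xi|^{-4},\qquad \|\na_{\la,\xi}V\|_{W^{1,s}(\R^2)}\lesssim\la^{2/s-2},
\end{equation}
and $\|\na V\|_2^2\lesssim\log(2/\la)$. Inserting \eqref{V1} shows that, for a constant $F_*$,
\begin{equation}\label{V3}
\int b\log b-\frac12\int bV=F_*+O(\la^{2-}).
\end{equation}
In the same way, splitting the second integral below at $|x-\xi|=1$ and using $|\la\partial_\la b|\le2b$,
\begin{equation}\label{V4}
P(\la):=\frac12\int bV-\vs\int(e^V-1)+8\pi\log\vs\qquad\text{satisfies}\quad|\la P'(\la)|\lesssim\la^{2-}.
\end{equation}

\subsection{Small solutions}
\begin{lemma}[Spreading criterion]\label{small}
There is $\eps_1>0$ such that, if $Y=\|u\|_2^2+\tau\|\na v\|_2^2\le\eps_1$ at some time, then alternative {\rm(i)} of Theorem \ref{main1} holds.
\end{lemma}
\begin{proof}
We have
\[
\tfrac12Y'=-\|\na u\|_2^2-\|\Delta v\|_2^2-\|\na v\|_2^2+\int\na u\cdot\na v-\tfrac12\int u^2\Delta v,
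\]
and $\|u\|_4^2\lesssim\|u\|_2\|\na u\|_2$. While $Y$ is small, Nash's inequality thus gives $Y'\le-cY^2$. Hence $Y\lesssim1/t$, $\|u\na v\|_1\lesssim1/t$ and $\|\na v\|_4\lesssim t^{-1/2}$. Duhamel's formula yields $\|u-MG_t\|_1\to0$ and
\[
\|u(t)-G_{t/2}*u(t/2)\|_\infty\lesssim t^{-1/4}\sup_{[t/2,t]}\|u\|_\infty .
\]
This implies first that $t\|u\|_\infty$ is bounded, and then the convergence in $L^\infty$.
\end{proof}

\section{States of finite dissipation}\label{static}
In this section $(u,v)$ is the value of a solution at a fixed positive time. Set
\[
f=\Delta v-v+u=\tau\partial_tv,\qquad g=K*f,\qquad\bar v=K*u=v+g,\qquad A=\|\na u-u\na\bar v\|_1 .
\]
Then $\|g\|_{H^2}\lesssim\|f\|_2\lesssim\sqrt D$ and $\na u-u\na\bar v=u\na w-u\na g$.

\subsection{Decomposition into bubbles}
Fix $m_0\in(7\pi,8\pi)$, with $m_0>M/2$ if $M<16\pi$.

\begin{lemma}[Bubble decomposition]\label{dec}
There is a small $c>0$ with the following property. Let $r_0=c/\max(1,A)$ and $\omega(\rho)=A\rho+\rho^{2-}$. There are $N\ge0$ bubbles $b_i=b_{\la_i,\xi_i}$, with $\la_i\le r_0/10$ and $|\xi_i-\xi_j|\ge4r_0$ for $i\neq j$, such that:
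\begin{itemize}
\item[(i)] $B^i:=B(\xi_i,r_0)$ carries mass at least $m_0$. On $B^i$ we have $\bar v=\log b_i+c_i+O(\omega(d_i))$ for a constant $c_i$, and $\|u-b_i\|_{L^1(B(\xi_i,\la_i))}\le\min(1,C\omega(\la_i))$.
\item[(ii)] $h:=u-\sum b_i$ satisfies $\|h\|_{L^{3/2}(B(x,r_0))}\lesssim r_0^{-2/3}$ for every $x$.
\end{itemize}
\end{lemma}
\begin{proof}
\step1 Let $\partial$ be the complex derivative, $\psi=e^{-\bar v/2}$ and $q=\partial^2\psi/\psi$. Since $\Delta\bar v=\bar v-u$,
\[
8\bar\partial q=(\partial u-u\partial\bar v)+\partial(\bar v^2/2-\bar v).
\]
So $q$ is the Cauchy transform of a function of $L^1$ norm at most $A$, plus the Beurling transform of a function bounded in every $L^s$, $1<s<\infty$. Hence $\rho^{2/3}\|q\|_{L^{3/2}(B)}\lesssim\omega(\rho)$ on any disc $B$ of radius $\rho\le1$.

Let $\mathcal P$ be the real span of $1,x_1,x_2,|x|^2$, and
\[
\|\phi\|_B=\sup_B|\phi|+\rho^{1/3}\|\na\phi\|_{L^3(B)}+\rho^{2/3}\|D^2\phi\|_{L^{3/2}(B)}.
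\]
By Lemma \ref{korn} and Sobolev's inequality, there is $\Pi_B\in\mathcal P$ with
\begin{equation}\label{app}
\|\psi-\Pi_B\|_B\lesssim\omega(\rho)\sup_B\psi .
\end{equation}
We also use an elementary fact. If $\Pi\in\mathcal P$ satisfies $|\Pi|\le2S$ and $\Pi\ge\Pi(x_1)-\theta S$ on $B(x_1,\rho)$, with $\theta\le1$, then
\begin{equation}\label{poly}
\Pi=\Pi(x_1)+\kappa|x-x_1|^2+O(\sqrt\theta S)\quad\text{on }B(x_1,2\rho),
\end{equation}
where $\kappa$ is its leading coefficient. To see this, evaluate $\Pi$ at distance $\sqrt\theta\rho$ from $x_1$ in the direction $-\na\Pi(x_1)$.

\step2 Fix a small $\eta>0$, and then $c$ so that the factor in \eqref{app} is at most $\eta$ for $\rho\le10r_0$. Given $x_0$, let $B^*=B(x_0,10r_0)$ and $S=\sup_{B^*}\psi$. If $\psi\ge\eta S$ on $B(x_0,r_0)$, then \eqref{app} and $u=\bar v+2\Delta\log\psi$ give $\|u\|_{L^{3/2}(B(x_0,r_0))}\lesssim r_0^{-2/3}$. We then call $x_0$ regular.

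Otherwise $\psi(x_1)<\eta S$ for some $x_1\in B(x_0,r_0)$. By \eqref{app} and \eqref{poly}, $\psi=\kappa|x-x_1|^2+O(\sqrt\eta S)$ on $B^*$, and necessarily $\kappa r_0^2\gtrsim S$. So the minimum of $\psi$ on $B^*$ is attained within $C\eta^{1/4}r_0$ of $x_1$. Take this minimum point as the origin and put $S(\rho)=\sup_{B_\rho}\psi$. There is $\la_0\lesssim\eta^{1/4}r_0$ with $S(\la_0)=2\psi(0)$.

\step3 For $\la_0\le\rho\le8r_0$, let $\kappa_\rho$ be the leading coefficient of $\Pi_{B_\rho}$. By \eqref{app} and \eqref{poly},
\[
\psi=\psi(0)+\kappa_\rho|x|^2+O\big(\omega(\rho)^{1/2}S(\rho)\big)\quad\text{on }B_\rho .
\]
As $S(\rho)\ge2\psi(0)$, the quantities $\kappa_\rho\rho^2$ and $S(\rho)$ are comparable. Comparing \eqref{app} at radii $\rho\le\rho'\le2\rho$ gives $|\kappa_\rho-\kappa_{\rho'}|\lesssim\omega(\rho)\kappa_{\rho'}$. The sum of $\omega$ over dyadic radii is small, so all the $\kappa_\rho$ are comparable to $\kappa_{\la_0}$.

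An element of $\mathcal P$ bounded by $1$ on $B_{\rho_1}$ has norm $O(\rho^2/\rho_1^2)$ on $B_\rho$ for $\rho\ge\rho_1$. Summing over dyadic radii, $\Pi:=\Pi_{B_{\la_0}}$ therefore satisfies
\[
\|\psi-\Pi\|_{B_\rho}\lesssim\omega(\rho)\kappa_{\la_0}\rho^2\qquad(\la_0\le\rho\le8r_0).
\]
Moreover $\Pi=\kappa_{\la_0}(\la^2+|x-\xi|^2)$ with $|\xi|+|\la-\la_0|\lesssim\sqrt\eta\la_0$. Thus $\phi=\log(\psi/\Pi)$ obeys $|\phi|\lesssim\omega(d)$ and $\|\Delta\phi\|_{L^{3/2}(\rho\le d\le2\rho)}\lesssim\omega(\rho)\rho^{-2/3}$ in $B(\xi,7r_0)$. Since $u=b_{\la,\xi}+\bar v+2\Delta\phi$, summation gives
\[
\|u-b_{\la,\xi}\|_{L^{3/2}(B(\xi,\rho))}\lesssim\omega(\rho)\rho^{-2/3}\qquad(\la\le\rho\le7r_0).
\]
For small $\eta$ this proves (i) for the bubble $b_{\la,\xi}$.

\step4 Among the centres $\xi$ so obtained, choose a maximal $4r_0$-separated family. It has at most $M/m_0$ elements. If $x$ is within $6r_0$ of a chosen centre, (ii) follows from the last estimate for the nearest one. Otherwise $x$ is regular. In both cases the remaining bubbles are $O(r_0^{-2})$ on $B(x,r_0)$.
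\end{proof}

From now on $V_i=K*b_i$, $b=\sum b_i$, $V=\sum V_i$ and $\Omega=\R^2\setminus\bigcup B^i$.

\subsection{Boundedness from below of the energy}
\begin{lemma}[Energy and flux]\label{flux}
We have $F\ge-C\log(2+A)-M\log(1+I)$. Moreover:
\begin{itemize}
\item[(i)] If $N\le1$, then $A\lesssim D^{1/2}+D^{2/3}$.
\item[(ii)] If $u\ge\sigma$ on $\bigcup B^i$, with $0<\sigma\le1/2$, then
\[
\log\frac1{\la_i}\lesssim\log\frac{2+A}\sigma+\frac D\sigma,\qquad A\lesssim D^{2/3}+\Big(D\log\frac1\sigma\Big)^{1/2}+\frac D{\sqrt\sigma}.
\]
\end{itemize}
\end{lemma}
\begin{proof}
$\bullet$ Completing the square in $v$ gives
\begin{equation}\label{F1}
F=\int(u\log u-uV)+\frac12\int bV-\frac12\int h\,K*h+\frac12\|g\|_{H^1}^2 .
\end{equation}
On $B^i$ we have $\log b_i+V\lesssim\log(1/|x-\xi_i|)$. Replacing $u$ by $b_i$ there and using \eqref{V3},
\begin{equation}\label{F2}
F=NF_*-\sum_{i<j}\int b_iV_j+\int_\Omega u(\log u-V)-\frac12\int h\,K*h+\frac12\|g\|_{H^1}^2+\mathrm{Err},
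\end{equation}
where, with $h_i=u-b_i$,
\[
|\mathrm{Err}|\lesssim\sum_i\Big[\la_i^{2-}+\int_{\R^2\setminus B^i}b_i(|\log b_i|+V)+\int_{B^i}|h_i|\Big(\big|\log|h_i|\big|+\log\frac1{|x-\xi_i|}\Big)\Big].
\]
By Lemma \ref{dec}(ii) and $\|h\|_1\lesssim1$, each of $\|K*h\|_\infty$, $\sup_\Omega V$, $\int b_iV_j$ ($i\ne j$) and $|\mathrm{Err}|$ is $O(\log(2+A))$. With \eqref{carl} this gives the lower bound.

$\bullet$ On a unit square $Q$ we have $\|h\|_{L^{3/2}(Q)}\lesssim r_0^{-2}$, hence $\|h\|_{L^{24/23}(Q)}\lesssim r_0^{-1/4}\|h\|_{L^1(Q)}^{7/8}$. Summing over squares with the Sobolev and Cauchy-Schwarz inequalities,
\[
\int|h||\na g|\lesssim(1+A)^{1/4}\sqrt D .
\]
Let $\beta_i$ be the mean of $\na g$ on $B(\xi_i,\la_i)$. Poincar\'e's inequality on dyadic discs gives $\int b_i|\na g-\beta_i|\lesssim\sqrt D$ and $|\beta_i|\lesssim(D\log(1/\la_i))^{1/2}$. Consequently
\begin{equation}\label{Ab}
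A\lesssim(1+A)^{1/4}\sqrt D+\sum|\beta_i| .
\end{equation}
Since $\na K$ is odd, $\int u\na g=\int u\na w=O(\sqrt D)$. If $N=1$ this bounds $|\beta_1|$ by the first term of \eqref{Ab}, and (i) follows.

$\bullet$ On $B^i$, $w=\log u-\log b_i-c_i+O(1+\sqrt D)$. By Jensen's inequality, the mean of $w$ on $B(\xi_i,\la_i)$ is at most $-c_i+C(1+\sqrt D)$. Its mean on $B^i$ is at least $-c_i+\log(\sigma r_0^4/\la_i^2)-C(1+\sqrt D)$. The two means differ by at most
\[
C(\log(1/\la_i))^{1/2}\|\na w\|_{L^2(B^i)}\lesssim(\log(1/\la_i)D/\sigma)^{1/2}.
\]
This proves the first bound in (ii), and \eqref{Ab} gives the second.
\end{proof}

\subsection{Small dissipation}
Let $\mu=D+A^2$ and $e=u-z-b$, and set
\begin{gather*}
W=64\pi^2\sum_{i<j}K(\xi_i-\xi_j),\qquad\FF_i=64\pi^2\sum_{j\ne i}\na K(\xi_i-\xi_j),\\
D_i=\int_{B^i}u|\na w|^2+\|f\|_2^2 .
\end{gather*}
Since $z\le u$, we have $4\|\na\sqrt z\|_2^2\le D$. The Gagliardo-Nirenberg inequality gives
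\begin{equation}\label{zs}
\|z\|_s\lesssim\|z\|_1^{1/s}D^{1-1/s}\qquad(1\le s<\infty).
\end{equation}

\begin{lemma}[Structure of almost stationary states]\label{str}
There is $\mu_0>0$ such that, if $\mu\le\mu_0$, then either Lemma \ref{small} applies, or $N\ge1$ and:
\begin{itemize}
\item[(i)] $\la_i^2+\|e\|_1+\|K*e\|_{H^1}\lesssim\mu^{1-}$ and $\|e\|_{3/2}\lesssim1$. Moreover $\|v-V\|_\infty\lesssim\|f\|_2+\mu^{1-}$ and $\|v-V\|_{H^1}\lesssim\mu^{1/2}$.
\item[(ii)] $F=NF_*+\int z\log z-W+O(\mu^{1-})$.
\item[(iii)] $\int_{B^i}e^{V_i}\big(\sqrt z-\sqrt{\vs(\la_i)}\big)^2\lesssim D_i+W^2+\mu^{2-}$.
\item[(iv)] $W\lesssim\max_i(D_i\log(1/\la_i))^{1/2}+\mu^{1-}$.
\item[(v)] If $N=1$ and $\rho\ge1$, then $\int_{|x-\xi_1|\ge\rho}u|\na v|^2\lesssim\mu^{1-}(\mu^{2-}+\|f\|_2^2+e^{-\rho})$.
\end{itemize}
\end{lemma}
\begin{proof}
Now $r_0=c$ and $\|v-V\|_\infty\lesssim1$. Hence $e^v$ is comparable to $d_i^{-4}$ on $B^i$, and $u\lesssim z$ outside the discs $B(\xi_i,r_0/4)$. If $N=0$, then \eqref{zs} gives $\|u\|_2+\|v\|_{H^1}\lesssim\sqrt D$, so Lemma \ref{small} applies. Assume $N\ge1$.

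\step1 We work on $B^i$ and drop the index from $\la,\xi,d$. Let $a$ be the mean of $\sqrt z$ on $B(\xi,\la)$. By Lemma \ref{hardy},
\begin{equation}\label{hp}
\int_{B^i}d^{-2}e^v(\sqrt z-a)^2\lesssim D_i .
\end{equation}
Put $\omega_1(d)=\sqrt\mu\,d^{1-}+d^{2-}$. Lemma \ref{dec}(i) and $|g-g(\xi)|\lesssim\sqrt D\,d^{1-}$ show that $a^2e^v=\vartheta b_ie^{O(\omega_1(d))}$ for some constant $\vartheta>0$.

On $B(\xi,\la)$ the mass of $b_i$ is $4\pi$, that of $u$ is $4\pi+O(\omega(\la))$, and $\|\sqrt u-ae^{v/2}\|_{L^2}\lesssim\la\sqrt D$ by \eqref{hp}. So $\vartheta=e^{O(\omega_1(\la))}$, and $a$ is comparable to $\la$. By \eqref{hp} and \eqref{zs}, $a^2\lesssim D+\int_{B^i}z\lesssim D^{1-}$. Thus $\la^2\lesssim\mu^{1-}$, and by \eqref{hp} again
\[
\int_{B^i}|u-b_i|\le\int_{B^i}e^v|z-a^2|+C\int_{B^i}b_i\,\omega_1(d)\lesssim D+\la^{1-}\sqrt\mu+\la^{2-}\lesssim\mu^{1-}.
\]

\step2 On $\bigcup B^i$, the function $h$ is $O(\mu^{1-})$ in $L^1$ and bounded in $L^{3/2}$. On $\Omega$, $|h|\lesssim z+b$. Interpolation and \eqref{zs} give $\|K*h\|_\infty\lesssim\mu^{1-}$ and $\|K*h\|_{H^1}\lesssim\mu^{1/2}$. Since $v-V=K*h-g$, the bounds on $v-V$ follow.

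On $\Omega$ we have $0\le u-z\lesssim z(V+|v-V|)$. By \eqref{zs} and H\"older's inequality, the integrals over $\Omega$ of $u-z$, $(u-z)|\log z|$ and $u|v-V|$ are $O(\mu^{1-})$. So is the integral of $z(1+|\log z|)$ over $B^i$. This completes (i). In \eqref{F2} we now have $\mathrm{Err}=O(\mu^{1-})$ and $\sum_{i<j}\int b_iV_j=W+O(\mu^{1-})$, whence (ii).

Comparing $a^2e^v=b_ie^{O(\omega_1(d))}$ with \eqref{V1} at $x=\xi_i$ gives $a^2/\vs(\la_i)=1+O(W+\|f\|_2+\mu^{1-})$. Together with \eqref{hp} this is (iii).

\step3 Let $\chi$ be a radial cut-off, equal to $1$ on $B_{r_0/4}$ and supported in $B_{r_0/2}$, and let $\chi_i=\chi(\cdot-\xi_i)$. Since $\na K$ is odd, and $\|\chi_iu-b_i\|_s\lesssim\mu^{1-\eps}$ for $s$ close to $1$,
\begin{multline}\label{force}
-\int\chi_iu\na w=\int u\na\chi_i+\int\chi_iu\,\na K*((1-\chi_i)u)\\
+\int f\na V_i+O(\mu^{1-}\|f\|_2).
\end{multline}
By (i), the first two terms on the right add up to $\FF_i+O(\mu^{1-})$. So $|\FF_i|$ is bounded by the right-hand side of (iv).

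Given $i\ne j$, let $\nu=(\xi_i-\xi_j)/|\xi_i-\xi_j|$, and sum $\FF_l\cdot\nu$ over the $l$ with $\xi_l\cdot\nu\ge\xi_i\cdot\nu$. The forces between these points cancel, and all the others have the same sign. Hence $|\na K(\xi_i-\xi_j)|\lesssim\max_l|\FF_l|$. As $K\lesssim|\na K|$ for $|x|\ge r_0$, (iv) follows.

\step4 Write
\[
\na v=K*\na z+\na K*((u-z)1_\Omega)+\na K*((u-z)1_{B^1})-\na g .
\]
By \eqref{zs}, $\|\na z\|_p\lesssim D^{1-\eps}$ for $p<2$ close to $2$, and $\|(u-z)1_\Omega\|_2\lesssim\|zv\|_{L^2(\Omega)}\lesssim\mu^{1-}$. So for $s>2$ the norm of $\na v$ in $L^s(|x-\xi_1|\ge\rho)$ is $O(\mu^{1-}+\|f\|_2+e^{-\rho/2})$. H\"older's inequality, with $s$ close to $2$, gives (v).
\end{proof}

\section{Lower bounds on the density}\label{lower}
From now on $(u,v)$ is a global solution. Set
\[
y(t)=\int_0^tD,\qquad D^*(t)=\sup_{0<h\le t/2}\frac1h\int_{t-h}^tD\ \ge D(t).
\]
We call $t$ \emph{quiet} if $D^*(t)\le t^{-1/2}$.

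\subsection{Negative moments}
\begin{lemma}[From moments to pointwise bounds]\label{moser}
Let $t_0\ge2$, $0<h\le\min(1,1/D^*(t_0))$, $\eta\ge0$ and $0<p_0\le1$. Let $\rho(x)>0$ satisfy $|\na\log\rho|+|\Delta\log\rho|\le C_0$, and assume that $Y=\rho/(u+\eta)$ is bounded in $L^{p_0}\cap L^\infty$ on $[t_0-h,t_0]$. Then
\[
\|Y(t_0)\|_\infty\le(2/h)^{C/p_0}\|Y(t_0-h)\|_{p_0},
\]
where $C$ depends only on $C_0$ and on the solution.
\end{lemma}
\begin{proof}
The key point is the one-sided bound $\Delta v\le|f|+v$. It gives, for $\ell=\log Y$,
\[
\partial_t\ell\le\Delta\ell-\na v\cdot\na\ell+|f|+v+C|\na v|+C .
\]
Let $p=p_0(h/(t_0-t))^{1/4}$, $X=Y^p/\int Y^p$ and $J=\|\na\sqrt X\|_2^2$. Then $\int X\Delta\ell=-4J/p$ and $-\int X\na v\cdot\na\ell=p^{-1}\int X\Delta v$. We use the logarithmic Sobolev inequality $\int X\log X\le\log J$, the bounds $\|X\|_s\lesssim J^{1-1/s}$, and \eqref{vb}:
\begin{align*}
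\frac d{dt}\log\|Y\|_p&\le\frac{p'}{p^2}\log J-\frac{4J}p+C\Big(1+\frac1p\Big)\big(\|f\|_2J^{1/2}+J^{2/3}+1\big)\\
&\le\frac{p'}{p^2}\log\frac{p'}p+C\Big(p+\frac1p\Big)D+C\Big(p^2+\frac1p\Big).
\end{align*}
A dyadic decomposition near $t_0$ gives $\int pD\lesssim hD^*(t_0)\le1$. So the integral of the right-hand side over $(t_0-h,t_0)$ is at most $Cp_0^{-1}\log(2/h)$.
\end{proof}

If $u_0\ge c(1+|x|^2)^{-k}$, the comparison principle shows that on bounded time intervals
\begin{equation}\label{tail}
u(t,x)\ge c(t)(1+|x|^2)^{-k}.
\end{equation}

\begin{lemma}[A crude bound]\label{crude}
Assume $u_0\ge c(1+|x|^2)^{-k}$. For $T$ large and $2\le t\le T$,
\[
-\log u(t,x)\le CT^{1/5}\log(T+|x|+D^*(t)).
\]
\end{lemma}
\begin{proof}
Let $\beta=T^{-1/10}$, $\delta=\beta^2/4\tau$, $\phi=(T+|x|^2)^{-k-2}$, $U=\log u$ and $X=\phi u^{-\delta}e^{-\beta v}$. By \eqref{tail}, $X$ is integrable. With $a=\na\log X=\na\log\phi-\delta\na U-\beta\na v$, the inequality $\tau\partial_tv\ge\Delta v-v$ gives
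\[
\frac d{dt}\int X\le\int X\Big[a\cdot\Big(\delta\na U+\Big(\frac\beta\tau-\delta\Big)\na v\Big)-\delta|\na U|^2+\delta\na U\cdot\na v+\frac\beta\tau v\Big].
\]
For small $\beta$ the bracket is at most
\[
-\frac\delta4|\na U|^2-\frac{\beta^2}{2\tau}|\na v|^2+C|\na\log\phi|^2+\frac\beta\tau v\le-c|a|^2+\frac CT+\frac\beta\tau v .
\]
By \eqref{vb}, $\beta\int Xv\lesssim\beta\|\na\sqrt X\|_2^{9/5}\|X\|_1^{1/10}$. Young's inequality gives $\frac d{dt}\int X\le\frac CT\int X$, so $\int X\le C$ on $[0,T]$.

Also $\int\phi e^{\beta v}\le C$ by \eqref{vb}, hence $\int\phi u^{-\delta/2}\le C$. We conclude by Lemma \ref{moser} with $\rho=\phi^{2/\delta}$, $p_0=\delta/2$ and $\eta=0$. Its assumption on $\rho$ holds uniformly because $\delta\sqrt T\to\infty$.
\end{proof}

\subsection{An almost optimal bound}
\begin{proposition}[Gaussian lower bound]\label{sharp}
Assume $y(t)\lesssim t^{1/4}$ for $t\ge1$, and let $\kappa\in(0,1)$. There are $t_1,R>0$ such that, for all large quiet $t_0$ and all $x_0,x_1$ with $|x_0-x_1|^2\le t_0\log t_0$,
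\[
u(t_0,x_0)\ge t_0^{-1-\kappa}e^{-|x_0-x_1|^2/t_0}\,\sigma_1,\qquad\sigma_1:=\inf_{B(x_1,R)}u(t_1).
\]
\end{proposition}
\begin{proof}
\step1 We cut holes around the aggregates. Let $\phi$ be a cut-off whose support carries mass at most $\eps_0$. Expanding the square and using $\Delta v\ge-u-|f|$,
\[
\int\phi^2u|\na w|^2\ge\int\phi^2\frac{|\na u|^2}u-4\int u|\na\phi|^2-\int\phi^2(3u^2+f^2).
\]
On the other hand
\[
\int\phi^2u^2\lesssim\|\na(\phi u)\|_1^2\lesssim\eps_0\int\Big(\phi^2\frac{|\na u|^2}u+u|\na\phi|^2\Big).
\]
For a small absolute constant $\eps_0$ it follows that
\begin{equation}\label{epsreg}
\int\phi^2u^2\lesssim\int\big(\phi^2u|\na w|^2+\phi^2f^2+u|\na\phi|^2\big).
\end{equation}

Let $\eps>0$ be small. If $R_1/R_0$ is large enough in terms of $\eps$, there is a smooth $\phi_0$ with $1_{B_{R_0}}\le\phi_0\le1_{B_{R_1}}$ and $\|\na\phi_0\|_2\le\eps$. Set $\chi=\Theta(\phi_0*u)$, where $\Theta$ is a smooth cut-off equal to $1$ on $[0,\eps_0/2]$ and to $0$ on $[\eps_0,\infty)$. Then
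\begin{gather*}
|\{\chi<1\}|\lesssim R_1^2,\qquad\|\na\chi\|_2\lesssim\eps,\qquad\|\na\chi\|_1\lesssim\eps R_1,\\
\|\partial_t\chi\|_1\lesssim\eps R_1\sqrt D,\qquad\|\chi\na v\|_2^2\lesssim D+R_0^{-2}.
\end{gather*}
For the last bound, note that $B(x,R_0)$ carries mass at most $\eps_0$ when $\chi(x)\neq0$. Summing \eqref{epsreg} over a covering bounds $\int u^2$ by $C(D+R_0^{-2})$ on the $R_0/4$-neighbourhood of $\{\chi\ne0\}$. The rest of $u$ contributes at most $M\|\na K\|_{L^2(|x|\ge R_0/4)}\lesssim R_0^{-1}$ to $\|\chi\na v\|_2$.

\step2 Let $G=G_t(x-x_1)$, $\tilde G=G_{t_0-t}(x-x_0)$ and $\rho=G\tilde G/G_{t_0}(x_0-x_1)$. Thus $\rho$ is a translate of $G_\theta$, where $\theta=t(t_0-t)/t_0$. It satisfies $\partial_t\rho+\na\cdot(\rho a)=0$ with $a=\na\log(\tilde G/G)$. Set
\[
s=\frac u{\sigma_1G},\qquad\Phi(s)=\log\frac{1+s}{t_0^{-1}+s},\qquad J=\int\rho\chi^2\Phi(s).
\]
We have $0\le\Phi\le L:=\log t_0$ and $\Phi'^2\le\Phi''\le s^{-2}$. A direct computation gives
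\begin{multline*}
J'=\int\rho\,\Phi\,(\partial_t+a\cdot\na)\chi^2-\int\rho\na s\cdot\na(\chi^2\Phi')\\
+\int\rho s\na v\cdot\big(\na(\chi^2\Phi')+\chi^2\Phi'\na\log\tilde G\big).
\end{multline*}
The term $-\int\rho\chi^2\Phi''|\na s|^2$ absorbs the other terms containing $\na s$. Let $\Gamma=\theta^{-1/2}+(L/t_0)^{1/2}$. Then $\rho\lesssim1/\theta$, $\rho|a|\lesssim\Gamma/\theta$ and $\int\rho|\na\log\tilde G|^2\lesssim\Gamma^2$. By Step 1,
\begin{equation}\label{Jp}
J'\lesssim\frac{\eps R_1L}\theta(\sqrt D+\Gamma)+\frac{D+R_0^{-2}}{\eps\theta}+\eps\Gamma^2 .
\end{equation}

\step3 On $[t_1,t_0-t_1]$ we take $R_0=1/\eps$, where $t_1=R_1^4/\eps$. We use the bound on $y$ for $t\le t_0/2$, and the quietness of $t_0$ for $t\ge t_0/2$. As $t_0\to\infty$ they give
\[
\int\frac{\sqrt D+D+\Gamma}\theta\,dt\lesssim t_1^{-3/8}+o(1),\qquad\int\Gamma^2dt\lesssim L .
\]
So $J$ increases by at most $C\eps L$. Choose $R$ so large that $\rho(t_1)$ has mass at most $\eps$ outside $B(x_1,R)$. As $s(t_1)\ge1$ on this disc, $J(t_1)\le\log2+\eps L$.

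At time $t_0-t_1$ we switch to the cut-off with outer radius $\eps$. This changes $J$ by at most $CLR_1^2/t_1\lesssim\eps L$. By \eqref{Jp}, $J$ then increases by at most $C\eps L+C_\eps$ on $[t_0-t_1,t_0-1]$. Finally, removing the cut-off costs $C\eps^2L$. Hence, for large $t_0$,
\[
\int\rho\,\Phi(s)\lesssim\eps L\qquad\text{at time }t_0-1,
\]
with a constant independent of $\eps$.

\step4 We have $\Phi(s)\ge\kappa L/4$ if $s\le t_0^{-\kappa/2}$, and $\rho(t_0-1)$ is bounded below on any fixed disc centred at $x_0$. Given $\nu,R_2>0$, we can therefore choose $\eps$ so that
\[
u(t_0-1)\ge\sigma:=c\,\sigma_1t_0^{-1-\kappa/2}e^{-|x_0-x_1|^2/t_0}
\]
on $B(x_0,R_2)$, outside a set of measure $\nu$. Lemma \ref{moser}, with $h=p_0=1$ and the weight $\exp(-\sqrt{1+|x-x_0|^2})$, gives
\[
\frac1{u(t_0,x_0)+\eta}\le C_1\Big(\frac1\sigma+\frac{\nu+e^{-R_2/2}}\eta\Big).
\]
We fix $\nu$ and $R_2$ with $C_1(\nu+e^{-R_2/2})\le1/4$, and take $\eta=\sigma/4C_1$. Then $u(t_0,x_0)\ge\eta$.
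\end{proof}

\subsection{Proof of Theorem \ref{main2}}
\begin{proof}
$\bullet$ Let $\Gamma\ge2$ and $T\ge3$. We claim that
\begin{equation}\label{ode}
y\le\Gamma\log(T+D^*)\ \text{ on }[T-1,T]\quad\Longrightarrow\quad y(T-1)\lesssim\Gamma\log(T\Gamma).
\end{equation}
Suppose that $Y=y(T-1)$ is a large multiple of $\Gamma\log(T\Gamma)$. While $2^jY\le y\le2^{j+1}Y$ we have $D^*\ge\frac12\exp(2^jY/\Gamma)$. By the maximal inequality, this lasts for a time at most $C2^jY\exp(-2^jY/\Gamma)$. These times add up to less than $1$, which is impossible because $y(T)<\infty$.

$\bullet$ By \eqref{mom}, $I\lesssim(1+t)(1+y)$. Lemma \ref{flux} then gives
\begin{equation}\label{yA}
y\lesssim\log(2+t)+\log(2+A).
\end{equation}
If $M<16\pi$, then $N\le1$, and we conclude by Lemma \ref{flux}(i) and \eqref{ode}.

$\bullet$ Assume now the lower bound on $u_0$. The discs $B^i$ lie in $\{|x|\le1+\sqrt I\}$. By Lemmas \ref{flux}(ii) and \ref{crude}, \eqref{yA} becomes $y\lesssim T^{1/5}\log(T+D^*)$ on $[T-1,T]$. So $y\lesssim t^{1/4}$ by \eqref{ode}.

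The maximal inequality now shows that $[T,2T]$ contains a quiet time $t$ when $T$ is large. At that time, Proposition \ref{sharp} with $x_1=x_0$ and \eqref{tail} give $u\ge t^{-C}$ on $\{|x|\le1+\sqrt I\}$. By Lemma \ref{flux}(ii) and \eqref{yA}, $y(T)\le y(t)\lesssim\log T$.
\end{proof}

\section{Convergence}\label{conv}
In this section $(u,v)$ is global and satisfies \eqref{logb}, and Lemma \ref{small} never applies. We must prove alternative (ii). We denote by $T$ a large time, and $t$ is comparable to $T$ wherever both appear. The numerical exponents are not optimised.

\subsection{The number of bubbles is eventually constant}
Let $p=x/2t$ and
\[
\DD=\int z|\na w+p|^2+\int(u-z)\big(|\na w|^2+p\cdot\na w+|p|^2\big)+\tau\|\partial_tv\|_2^2 .
\]
Here $u-z\ge0$, and the second bracket is at least $\frac34\max(|\na w|^2,|p|^2)$. Since $\int zp\cdot\na w=-t^{-1}\int z$, we have
\begin{equation}\label{mono}
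\Big(F+\frac I{4t}\Big)'=-\DD-\frac1t\int z,\qquad D+\frac I{4t^2}\le2\DD+\frac{2M}t .
\end{equation}
By \eqref{logb} and \eqref{mom}, $\int_1^t\DD\lesssim\log t$ and $I\lesssim t\log t$ for $t\ge2$. By \eqref{mono} and the maximal inequality,
\begin{equation}\label{nq}
|\{t\in[T,2T]\text{ not quiet}\}|\lesssim T^{1/2}\int_{T/2}^{2T}\DD .
\end{equation}

Consider quiet times $t\to\infty$ at which $D\le t^{-0.9}$ and $I=o(t\log t)$. Proposition \ref{sharp} with $x_1=0$ gives $u\ge t^{-1-o(1)}$ on $B_{\sqrt t}$ and on $\{|x|\le1+\sqrt I\}$. By Lemma \ref{flux}(ii),
\begin{equation}\label{adm}
\mu\preceq D+tD^2,\qquad\log(1/\la_i)\preceq1+tD .
\end{equation}
So Lemma \ref{str} applies, with some $N=N(t)\ge1$. Since $z\gtrsim u$ on $\Omega$, the mass $m_z=\int z$ satisfies
\begin{equation}\label{mz}
m_z\ge t^{-o(1)},\qquad m_z=M-8\pi N(t)+O(\mu^{1-}).
\end{equation}
Lemma \ref{str}(ii), \eqref{carl}, and Jensen's inequality combined with \eqref{zs} give
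\begin{equation}\label{Fl}
-m_z\log(1+I)-C\le F\le m_z\log D+C .
\end{equation}

\begin{proposition}[Decay of the relative energy]\label{coarse}
There is $N\ge1$, with $m:=M-8\pi N>0$, such that
\[
\HH:=F+\frac I{4t}+m\log\frac{4\pi t}m-NF_*\qquad\text{satisfies}\qquad|\HH(T)|+\int_T^{2T}\DD\preceq T^{-3/4}.
\]
\end{proposition}
\begin{proof}
\step1 Since $\int_1^t\DD\lesssim\log t$, each interval $[T,T\exp(C\sqrt{\log T})]$ contains a quiet time with $\DD\le\sqrt{\log t}/t$. We obtain an increasing sequence $t_n\to\infty$ of such times with $\log t_{n+1}/\log t_n\to1$. By \eqref{mono}, $I(t_n)=o(t_n\log t_n)$. So \eqref{Fl} gives
\[
-F(t_n)/\log t_n=M-8\pi N(t_n)+o(1).
\]
As $F$ is non-increasing, $N(t_n)$ is eventually non-increasing, hence eventually equal to some $N\ge1$. By monotonicity $-F(t)/\log t\to m$. Therefore $\int_T^{2T}D=o(\log T)$, and \eqref{mom}, summed over dyadic intervals, gives $I=o(t\log t)$ for all large times.

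\step2 Let $\kappa=1/(100+M)$. Call $t$ \emph{admissible} if it is quiet and $\DD\le t^{-1+\kappa}$. At large admissible times \eqref{Fl} forces $N(t)=N$. By \eqref{adm}, $\mu\preceq t^{-0.98}$, and then \eqref{mz} gives $m>0$. By Lemma \ref{str},
\begin{equation}\label{Hs}
\HH=\int z\log\frac z{m_zG_t}+t\int(u-z)|p|^2-W+O(\mu^{1-}\log t).
\end{equation}
By the Gaussian logarithmic Sobolev inequality, the first term lies between $0$ and $t\int z|\na w+p|^2$. Hence $\HH\le\frac43t\DD+t^{-0.9}$.

Each $B^i$ carries mass of $u-z$ at least $1$, so $|\xi_i|^2\lesssim t^2\DD+1$. This implies $D_i\lesssim\DD+t^{-2}$. If moreover $\DD\preceq1/t$, then Lemma \ref{str}(iv) and \eqref{adm} give
\begin{equation}\label{Wb}
W\preceq\sqrt\DD+1/t,\qquad\text{and hence}\qquad(-\HH)_+\preceq\sqrt\DD+1/t .
\end{equation}

\step3 By \eqref{mono}, $\HH'=-\DD+(m-m_z)/t$, and we know that $\HH\preceq1$. Assume that $\int_T^{2T}\DD\preceq T^{-\beta}$ for all large $T$, with $0\le\beta<3/4$. This holds for $\beta=0$.

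By \eqref{nq}, the non-admissible times of $[T,2T]$ have measure $\preceq T^{1-\beta-\kappa}$. Consequently
\[
\HH'=-\DD+e_1\le-\frac3{4t}\HH+e_2,\qquad\int_T^{2T}(|e_1|+|e_2|)\preceq T^{-\beta-\kappa}+T^{-0.9}.
\]
Let $\beta'=\min(3/4,\beta+\kappa)$. Integrating the inequality gives $\HH_+\preceq t^{-\beta'}$.

The interval $[T,2T]$ contains an admissible time with $\DD\preceq T^{-1-\beta}$. Applying \eqref{Wb} at that time and using $\HH'\le e_1$, we get $(-\HH(T))_+\preceq T^{-\beta'}$, because $(1+\beta)/2\ge\beta'$. Thus $\int_T^{2T}\DD\preceq T^{-\beta'}$. Finitely many iterations reach the exponent $3/4$.
\end{proof}

Call $t$ \emph{calm} if it is quiet and $\DD\le t^{-1.02}$. Set
\[
\delta(t)=\sqrt{t\DD}+t^{-1/2},\qquad\sigma_*(t)=\frac m{4\pi t},
\]
and define $\la_*(t)$ by $\vs(\la_*)=\sigma_*$. The non-calm times of $[T,2T]$ have measure $\preceq T^{0.27}$. By Cauchy-Schwarz and \eqref{mono},
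\begin{equation}\label{nc}
\int_{[T,2T]\setminus\{\text{calm}\}}\sqrt D\preceq T^{-0.23},\qquad\int_T^{2T}\delta^2\preceq T^{1/4}.
\end{equation}

The function $\varphi=(z/mG_t)^{1/2}$ satisfies $\int G_t|\na\varphi|^2\lesssim\DD$. Whenever $|m_z-m|\lesssim\delta(t)$, the Gaussian Poincar\'e inequality and Sobolev's inequality therefore give
\begin{equation}\label{gauss}
\int G_t(\varphi-1)^2\lesssim\delta^2,\qquad\|\varphi-1\|_{L^s(B_{\sqrt t})}\le C_st^{1/s}\delta\quad(2\le s<\infty).
\end{equation}
Taking $s$ large, we see that every $L^q$ average of $\varphi-1$, $q<\infty$, over a disc of radius at least $r_0$ in $B_{\sqrt t}$ is $\preceq\delta$.

At calm times this applies, and we have
\begin{equation}\label{calm}
\begin{gathered}
\mu\preceq\frac1t,\qquad|\xi_i|^2\lesssim t\delta^2,\qquad\sqrt{D_i}+W+\|v-V\|_\infty\preceq\frac\delta{\sqrt t},\\
\frac{\la_i}{\la_*}-1\preceq\delta .
\end{gathered}
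\end{equation}
The last bound follows from Lemma \ref{str}(iii) and \eqref{gauss}. The bound on $W$ shows that
\begin{equation}\label{sep}
e^{-|\xi_i-\xi_j|}\preceq t^{-1/2}\qquad(i\ne j).
\end{equation}

\subsection{The motion of the bubbles}
\begin{proposition}[One bubble]\label{one}
We have $N=1$, and $\xi_1(t)$ converges as $t\to\infty$ along calm times.
\end{proposition}
\begin{proof}
\step1 Let $\chi$ be as in \eqref{force}, and $\mathbf m(x)=x\chi(x)$. By \eqref{nc}, at every large time $u(t)$ is within $t^{-0.2}$ of a calm state when tested against $1$-Lipschitz functions. By the implicit function theorem, the equation $\int u\,\mathbf m(x-\zeta)\,dx=0$ defines $N$ curves $\zeta_i(t)$ of class $C^1$, one near each bubble. They satisfy
\[
\Big(\int u\,\na\mathbf m(x-\zeta_i)\Big)\zeta_i'=-\int u\,\na\mathbf m(x-\zeta_i)\na w .
\]
Thus $|\zeta_i'|\lesssim\sqrt D$ at all times. At calm times, Lemma \ref{str}(i) gives
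\begin{equation}\label{zeta}
\zeta_i-\xi_i\preceq\frac1t,\qquad\zeta_i'\preceq\frac\delta{\sqrt t},\qquad8\pi\zeta_i'+\int\chi_iu\na w\preceq\frac\delta t .
\end{equation}

\step2 We refine \eqref{force} at calm times. Let $\mathcal R$ be the annulus $r_0/4\le|x-\xi_i|\le\frac1{10}\log t$. By \eqref{V2} and \eqref{gauss}--\eqref{sep},
\[
\|u-\sigma_*e^{V_i}\|_{L^3(\mathcal R)}\preceq(\delta+t^{-0.4})/t .
\]
Replace $u$ by $\sigma_*e^{V_i}$ on $\mathcal R$, in $\int u\na\chi_i$ and in the factor $(1-\chi_i)u$. The first integral then vanishes by symmetry. The field generated by $\mathcal R$ becomes odd about $\xi_i$ and of size $O(1/t)$. As $\|\chi_i(u-b_i)\|_1\preceq1/t$, its contribution is $\preceq t^{-2}$.

Beyond $\mathcal R$, the density $u$ is $\sum_{j\ne i}b_j1_{B^j}$ plus a function of size $\preceq1/t$ in $L^1+L^3$. The latter generates a field $\preceq t^{-1.1}$ on the support of $\chi_i$. The former contributes $\FF_i$, up to an error $\preceq t^{-3/2}$. Therefore
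\begin{equation}\label{newton}
8\pi\zeta_i'-\FF_i-\tau\int\partial_tv\,\na V_i\preceq\delta/t+t^{-1.1}.
\end{equation}

\step3 The last integral is a friction term. Let
\[
\Phi_i=V_{\la_*(t),\zeta_i(t)},\quad\tilde v=v-\sum\Phi_j,\quad\Lambda(t)=\tfrac12\|\na\Phi_i\|_2^2,\quad Q_i=\int\tilde v\,\na\Phi_i .
\]
By radial symmetry $\int\partial_t\Phi_i\na\Phi_i=-\Lambda\zeta_i'$, so that
\[
Q_i'=\int\partial_tv\,\na\Phi_i+\Lambda\zeta_i'-\sum_{j\ne i}\int\partial_t\Phi_j\na\Phi_i+\int\tilde v\,\na\partial_t\Phi_i .
\]
By \eqref{V2} and \eqref{vb} we have $\Lambda\preceq1$, $\Lambda'\preceq1/t$ and $Q_i'\preceq\sqrt D+t^{-3/2}$ at all times.

At calm times, \eqref{V2}, \eqref{calm} and \eqref{zeta} give $\|\Phi_i-V_i\|_{H^1}+\|\tilde v\|_{H^1}\preceq\delta$ and $\|\partial_t\Phi_i\|_2\preceq\delta/\sqrt t$. Hence the last term in $Q_i'$ is $\preceq\delta^2/\sqrt t$, and so is the error made by replacing $V_i$ with $\Phi_i$ in \eqref{newton}. By \eqref{V2} and \eqref{sep}, the terms with $j\ne i$ are $\preceq\delta t^{-3/4}$. Also $Q_i\preceq\delta\preceq t^{-0.01}$ at calm times, so $Q_i\preceq t^{-0.01}$ at all times by \eqref{nc}.

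Using \eqref{nc} once more,
\[
(8\pi+\tau\Lambda)\zeta_i'-\tau Q_i'=\FF_i1_{\rm calm}+e_i,\qquad\int_T^{2T}|e_i|\preceq T^{-0.1}.
\]
So $\tilde\zeta_i=\zeta_i-\tau Q_i/(8\pi+\tau\Lambda)$ satisfies
\[
\tilde\zeta_i'=\frac{\FF_i1_{\rm calm}}{8\pi+\tau\Lambda}+\tilde e_i,\qquad\int^\infty|\tilde e_i|<\infty .
\]

\step4 We have $\FF_i=-\sum_jc_{ij}(\xi_i-\xi_j)$ with $c_{ij}=c_{ji}\ge0$, and $\tilde\zeta_i=\xi_i+o(1)$ at calm times. Hence $\sum\tilde\zeta_i\cdot\FF_i\le0$ for large $t$, and $(\sum|\tilde\zeta_i|^2)^{1/2}$ stays bounded. This contradicts \eqref{sep} unless $N=1$. Then $\FF_1=0$, so $\tilde\zeta_1$ converges.
\end{proof}

The preceding results hold for any choice of origin, so we may assume that $\xi_1\to0$ along calm times. We drop the index $1$. By Step 1 above, at \emph{all} large times $u(t)-8\pi\delta_0$ is small when tested against Lipschitz cut-offs of unit discs. So Lemma \ref{dec} produces at most one bubble, and Lemma \ref{flux}(i) applies.

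There is thus $D_0>0$ with the following property. At every large time with $D\le D_0$, Lemma \ref{str} and \eqref{Hs} hold with $N=1$, $W=0$, $\mu\lesssim D$ and $|\xi|\le1$. Moreover $\xi\to0$ along any such times at which $D\to0$. By \eqref{Hs} and the Csisz\'ar-Kullback inequality, at these times
\begin{equation}\label{ck}
\|z-mG_t\|_1^2\preceq t^{-3/4}+D .
\end{equation}

\subsection{Dissipation on short intervals}
The bound of Proposition \ref{coarse} is dominated by the far field. We now remove this contribution, so as to get below the energy $1/T$ of an excursion of the scale.

\begin{proposition}[Local dissipation]\label{win}
For large $T$ there is a smooth function $\hat\sigma>0$ on $[T-1,T+1]\times\R^2$, independent of $x$ on $B_2$, with $\hat\sigma/mG_t-1\preceq T^{-0.36}$ on $B_{\sqrt T/2}$, such that
\[
D_\sigma:=\int u|\na(w-\log\hat\sigma)|^2+\tau\|\partial_tv\|_2^2
\]
satisfies $D\le2D_\sigma+T^{-0.49}$ and $\int_{T-1}^{T+1}D_\sigma\preceq T^{-1.02}$.
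\end{proposition}
\begin{proof}
Set $\theta=T^{0.98}$, $r=T^{1/6}$ and $\delta_1=T^{-0.36}$. By Proposition \ref{coarse} there are calm times $t_1\in[T-2\theta,T-\theta]$ and $t_2\in[T+\theta,T+2\theta]$ at which $\DD\le T^{-1.72}$, so that $\delta\lesssim\delta_1$. We write $\Ent(a|a')=a\log(a/a')-a+a'$.

\step1 \emph{The reference function.} Let $\sigma_s$ solve $\partial_s\sigma_s=\na\cdot(\na\sigma_s+p\sigma_s)$, where $p=x/2t_1$, starting from $z=z(t_1)$. Then
\[
\frac d{ds}\int\Ent(z|\sigma_s)=\int z\,\na\log\frac z{\sigma_s}\cdot(\na\log\sigma_s+p)\le\frac14\int z|\na w+p|^2 .
\]
Take $s=T^{1/2}$. Explicitly $\sigma_s=G_{s'}*\tilde z$, where $\tilde z=\ell^{-2}z(\cdot/\ell)$, $\ell=e^{-s/2t_1}$, and $s'=t_1(1-\ell^2)$ is comparable to $s$. For $t\in[t_1,t_2]$ define a solution of the heat equation by
\[
\sigma(t)=G_{\theta_t}*\tilde z+T^{-2}G_t,\qquad\theta_t=t-t_1+s' .
\]
Then
\begin{equation}\label{e1}
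\int\Ent(z(t_1)|\sigma(t_1))\lesssim T^{-1.22}.
\end{equation}
The same operations map $G_{t_1}$ to $G_t$. So \eqref{gauss} at time $t_1$, together with $\theta_t\lesssim T^{0.98}$, gives on $B_{\sqrt T/2}$
\[
\na^j(\sigma-mG_t)\preceq\delta_1T^{-1}\theta_t^{-j/2}\qquad(j=0,1,2).
\]

Let $\bar\sigma(t)=\sigma(t,0)$ and $\hat\sigma=\sigma+\chi_r(\bar\sigma-\sigma)$, where $\chi_r$ is a cut-off between $B_r$ and $B_{2r}$. The source $\mathcal S=(\partial_t-\Delta)\hat\sigma$ is supported in $B_{2r}$, equals $\bar\sigma'$ on $B_r$, and satisfies
\[
\mathcal S/\hat\sigma\preceq\varrho(t):=\frac1T+\frac{\delta_1}{r\sqrt{\theta_t}} .
\]
On $[t_1,t_2]$ we have $\sup\varrho\lesssim T^{-0.77}$, $\int\varrho\lesssim T^{-0.02}$ and $\int\varrho^2\preceq T^{-1.02}$.

Let $S=\log\hat\sigma$. We use the bounds above in $B_{2r}$, and Lemma \ref{heat} with $\sigma\ge T^{-2}G_t$ outside. They give $-\Delta S\lesssim T^{-1/2}$ and $|\na S|^2\lesssim T^{-1/2}(\log T+|x|^2/T)$. Hence $\int u|\na S|^2\preceq T^{-1/2}$, and $D\le2D_\sigma+T^{-0.49}$.

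\step2 \emph{Almost monotonicity.} Let
\[
E=\int\Ent(u|\hat\sigma)-\int uv+\frac12\|v\|_{H^1}^2+8\pi\log\bar\sigma .
\]
Since $\partial_tS=\Delta S+|\na S|^2+\mathcal S/\hat\sigma$, we find $E'=-D_\sigma+X_1+X_2$, with
\[
X_1=\int u\na v\cdot\na S,\qquad X_2=8\pi\frac{\bar\sigma'}{\bar\sigma}-\int(u-\hat\sigma)\frac{\mathcal S}{\hat\sigma}.
\]

If $D\ge T^{-0.4}$, then
\[
X_1=-\int u(\Delta S+\na w\cdot\na S)\le D/8\le D_\sigma/2 .
\]
If $D\le T^{-0.4}$, we use that $\na S$ vanishes on $B_r$. This gives
\[
X_1\le(\sqrt D+\sqrt{D_\sigma})\Big(\int_{|x|>r}u|\na v|^2\Big)^{1/2}\le\frac12D_\sigma+CD^{2-}+Ce^{-r/4}
\]
by Lemma \ref{str}(v). Here $D^{2-}\preceq T^{-0.4}\DD+T^{-2}$, whose integral over $[t_1,t_2]$ is $\preceq T^{-1.02}$.

If $D\le D_0$, Lemma \ref{str}(i) and \eqref{gauss} give
\[
X_2\preceq\varrho\Big(\DD+\frac1T+\int_{B_{2r}}|z-\hat\sigma|\Big)\preceq\varrho\Big(\frac1T+r^2\DD+r^2\sqrt{\DD/T}\Big),
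\]
where we used $r^2\delta_1\le1$. If $D>D_0$ the final bound is trivial, because $\DD\gtrsim1$. The three terms have time integrals $\preceq T^{-1.02}$, $T^{-1.18}$ and $T^{-1.05}$ respectively. Therefore
\begin{equation}\label{Emono}
\frac12\int_{t_1}^{t_2}D_\sigma\le E(t_1)-E(t_2)+C_\eps T^{-1.02+\eps}.
\end{equation}

\step3 \emph{The energy at $t_1$ and $t_2$.} Let $\vs=\vs(\la)$ and $P$ be as in \eqref{V4}. From \eqref{F1} we get the identity
\begin{multline*}
E=P(\la)-\frac12\int h\,K*h+\frac12\|g\|_{H^1}^2+\int_{B_r}\Ent(u|\vs e^V)+\int_{B_r^c}\Ent(u|\hat\sigma)\\
+\int_{B_r^c}\big(\vs(e^V-1)-uV\big)+\Big(\int_{B_r}u-8\pi\Big)\log\frac\vs{\bar\sigma}+(\bar\sigma-\vs)|B_r| .
\end{multline*}
By \eqref{calm}, $\vs/\bar\sigma-1\preceq\delta_1$, and $\int_{B_r}u-8\pi\preceq r^2/T$. With \eqref{V2}, the second line is $\preceq r^2\delta_1/T\le T^{-1.02}$. Also $\|g\|_{H^1}^2\lesssim T^{-1.72}$.

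Next, $h=z+e$, and $\|z-mG_t\|_2^2\preceq\delta_1/T$ by \eqref{gauss}, \eqref{zs} and interpolation. So $\int h\,K*h$ equals $\|K*mG_t\|_{H^1}^2$, up to an error $\preceq\delta_1^{1/2}/T$. The latter quantity has time derivative $O(t^{-2})$. Hence it changes by $O(T^{-1.02})$ between $t_1$ and $t_2$. By \eqref{V4} and \eqref{calm}, the change in $P(\la)$ is $\preceq T^{-1.02}$ too.

The two entropies are non-negative at $t_2$, and it remains to bound them at $t_1$. By \eqref{entc} and \eqref{calm},
\[
\int_{B_r}\Ent(u|\vs e^V)\preceq\int_{B_r}e^V\Ent(z|\vs)+\delta_1^2/T .
\]
We have $\Ent(z|\vs)\lesssim(\sqrt z-\sqrt\vs)^2\log T+z^6$ and $e^V\lesssim T^2$. So Lemma \ref{str}(iii), \eqref{gauss} and \eqref{zs} show that this entropy is $\preceq r^2\delta_1^2/T$.

Outside $B_r$, two applications of \eqref{entc} give
\[
\Ent(u|\hat\sigma)\lesssim\Ent(z|\sigma)+zv^2+\sigma\log^2(\hat\sigma/\sigma).
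\]
By \eqref{e1}, \eqref{zs} and Lemma \ref{str}(i), the integral over $B_r^c$ is $\preceq T^{-1.22}$. Thus $(E(t_1)-E(t_2))_+\preceq T^{-1.02}$, and \eqref{Emono} concludes the proof.
\end{proof}

\subsection{Proof of Theorem \ref{main1}}
\begin{proof}
If Lemma \ref{small} ever applies, then (i) holds. Otherwise Theorem \ref{main2} allows us to use the results of this section. Let $T\to\infty$ and write $\la_*=\la_*(T)$.

$\bullet$ A reference time. There is $t'\in[T-1,T+1]$ with $D_\sigma\preceq T^{-1.02}$ and $D\preceq T^{-3/4}$. At this time, consider $\varphi=(z/\hat\sigma)^{1/2}$ on $B_{\sqrt T/2}$. It satisfies $\int|\na\varphi|^2\lesssim TD_\sigma\preceq T^{-0.02}$. By \eqref{ck}, the mean of $(\varphi-1)^2$ is $\preceq T^{-0.36}$. Sobolev's inequality gives $\|\varphi-1\|_{L^2(B_2)}\preceq T^{-0.01}$. As $D_1\lesssim D_\sigma$, Lemma \ref{str}(iii) yields $\la(t')/\la_*\to1$. The point $\xi':=\xi(t')$ tends to $0$, and it will serve as $\xi(T)$ in the statement.

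$\bullet$ A dense set of times. Call $t\in[T-1,T+1]$ \emph{regular} if $D_\sigma\le T^{-0.01}$. The other times have measure $\preceq T^{-1.01}$, which is $o(\la_*^2)$. At regular times $D\to0$, so $\|v-V\|_\infty\to0$. Moreover
\[
\|v(t)-v(t')\|_2\preceq T^{-0.51},\qquad\text{which is }o(\la_*).
\]
Hence $V(t)-V(t')\to0$ in mean square over $B(\xi',\la_*)$. By \eqref{V1} the same holds for $\log(d(t)/d(t'))$. This forces $\la(t)/\la_*\to1$ and $|\xi(t)-\xi'|/\la_*\to0$, uniformly over regular times.

$\bullet$ All times. At regular times, Lemma \ref{str}(i) gives $\|u\|_{3/2}\lesssim\la_*^{-2/3}$ and $\|\na v\|_4\lesssim\|u\|_{4/3}+\|f\|_2\lesssim\la_*^{-1/2}$. Rescale space by $\la_*$ around $\xi'$, and time by $\la_*^2$. The rescaled solution solves \eqref{ks} with $\alpha=\la_*^2$, and these two norms become bounded. By the local theory, the rescaled $u$, its first derivatives in space and time, and $\na v$ are bounded on a fixed time interval around $T$.

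Pick a regular time $t''\le T$ with $T-t''=o(\la_*^2)$. By Lemma \ref{str}(i), \eqref{zs} and \eqref{ck},
\[
\|u(t'')-b_{\la_*,\xi'}-mG_T\|_1\to0,
\]
and the rescaled difference $u(t'')-b_{\la_*,\xi'}$ tends to $0$ in $L^1+L^2$. By the gradient bound it tends to $0$ uniformly. The bound on the time derivative gives $\la_*^2\|u(T)-b_{\la_*,\xi'}\|_\infty\to0$. Duhamel's formula gives
\[
\|u(T)-G_{T-t''}*u(t'')\|_1\lesssim\sqrt{T-t''}/\la_*\to0,
\]
so the convergence in $L^1$ also holds at time $T$.

Finally $m=M-8\pi$, and $\vs(\la_*)=m/4\pi T$ means $\la_*^2=e^{-4\gamma}m/2\pi T$. Undoing the normalisation $\alpha=1$ gives (ii).
\end{proof}

\appendix
\section{Two Poincar\'e type inequalities}
\begin{lemma}[Traceless Hessian]\label{korn}
For real $\psi\in W^{2,3/2}(B_1)$ there is $\Pi\in\mathcal P$ with $\|\psi-\Pi\|_{W^{2,3/2}}\lesssim\|\partial^2\psi\|_{3/2}$.
\end{lemma}
\begin{proof}
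The function $\partial^2\psi$ controls the traceless part of $D^2\psi$. Since $\psi$ is real and $\partial\Delta\psi=4\bar\partial\partial^2\psi$, it also controls $\na\Delta\psi$ in $W^{-1,3/2}$. By the inequality of Ne\v cas \cite{Ne}, it controls $\Delta\psi$ minus its mean in $L^{3/2}$. Poincar\'e's inequality concludes.
\end{proof}

\begin{lemma}[Hardy inequality]\label{hardy}
Let $\la\le r_0$, $d^2=\la^2+|x|^2$, and let $a$ be the mean of $\phi$ on $B_\la$. Then $\int_{B_{r_0}}d^{-6}(\phi-a)^2\lesssim\int_{B_{r_0}}d^{-4}|\na\phi|^2$.
\end{lemma}
\begin{proof}
Let $\rho_j=\min(2^j\la,r_0)$, stopping at $r_0$, and $e_j=\|\na\phi\|_{L^2(B_{\rho_j})}$. Poincar\'e's inequality gives $\|\phi-a\|_{L^2(B_{\rho_j})}\lesssim\rho_j\sum_{l\le j}e_l$. By Young's inequality for sequences,
\[
\sum_j\rho_j^{-4}\Big(\sum_{l\le j}e_l\Big)^2\lesssim\sum_j\rho_j^{-4}e_j^2\lesssim\int_{B_{r_0}}d^{-4}|\na\phi|^2 .\qedhere
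\]
\end{proof}

\section{Entropy and heat kernel estimates}
Let $\rho=(1+I)^{-1}e^{-|x|^2/(1+I)}$. From $\phi\log\phi\ge\phi\log\rho-\rho$ we get, for $0\le\phi\le u$,
\begin{equation}\label{carl}
\int\phi\log\phi\ge-\log(1+I)\int\phi-1-\pi .
\end{equation}
The quantity $\Ent(a|a')$ is comparable to $(\sqrt a-\sqrt{a'})^2\log(2+a/a')$. Treating $a\le4a'$ and $a\ge4a'$ separately, we obtain for bounded $\nu$
\begin{equation}\label{entc}
\Ent(ae^\nu|a')\lesssim\Ent(a|a')+\nu^2\min(a,a').
\end{equation}

\begin{lemma}[Bounds of Li-Yau type]\label{heat}
If $\sigma=G_\theta*\phi$ with $0\le\phi\in L^1$, $\phi\not\equiv0$, then
\[
-\Delta\log\sigma\le\frac1\theta,\qquad|\na\log\sigma|^2\le\frac1\theta\log\frac{\|\phi\|_1}{4\pi\theta\sigma}.
\]
\end{lemma}
\begin{proof}
Under the probability measure $G_\theta(x-x')\phi(x')\,dx'/\sigma(x)$, the vector $(x'-x)/2\theta$ has mean $\na\log\sigma$ and variance $\Delta\log\sigma+1/\theta$. The mean of $\exp(|x-x'|^2/4\theta)$ is $\|\phi\|_1/4\pi\theta\sigma$. Both bounds follow, the second by Jensen's inequality.
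\end{proof}

\begin{thebibliography}{99}
\bibitem{BGK} P. Biler, I. Guerra and G. Karch, \emph{Large global-in-time solutions of the parabolic-parabolic Keller-Segel system on the plane}, Commun. Pure Appl. Anal. 14 (2015).
\bibitem{B6} A. Blanchet, J. A. Carrillo, D. Kinderlehrer, M. Kowalczyk, Ph. Lauren\c cot and S. Lisini, \emph{A hybrid variational principle for the Keller-Segel system in $\R^2$}, ESAIM Math. Model. Numer. Anal. 49 (2015).
\bibitem{BCM} A. Blanchet, J. A. Carrillo and N. Masmoudi, \emph{Infinite time aggregation for the critical Patlak-Keller-Segel model in $\R^2$}, Comm. Pure Appl. Math. 61 (2008).
\bibitem{BM} H. Brezis and F. Merle, \emph{Uniform estimates and blow-up behavior for solutions of $-\Delta u=V(x)e^u$ in two dimensions}, Comm. Partial Differential Equations 16 (1991).
\bibitem{BC} F. Buseghin and C. Collot, \emph{Determination of the long-time dynamics for the 2D Keller-Segel equation at critical mass}, arXiv:2606.20866.
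\bibitem{CC} V. Calvez and L. Corrias, \emph{The parabolic-parabolic Keller-Segel model in $\R^2$}, Commun. Math. Sci. 6 (2008).
\bibitem{CEM} L. Corrias, M. Escobedo and J. Matos, \emph{Existence, uniqueness and asymptotic behavior of the solutions to the fully parabolic Keller-Segel system in the plane}, J. Differential Equations 257 (2014).
\bibitem{DS} E. B. Davies and B. Simon, \emph{Ultracontractivity and the heat kernel for Schr\"odinger operators and Dirichlet Laplacians}, J. Funct. Anal. 59 (1984).
\bibitem{D5} J. D\'avila, M. del Pino, J. Dolbeault, M. Musso and J. Wei, \emph{Existence and stability of infinite time blow-up in the Keller-Segel system}, arXiv:1911.12417.
\bibitem{GJM} J. A. G\'alvez, A. Jim\'enez and P. Mira, \emph{The geometric Neumann problem for the Liouville equation}, arXiv:1104.2454.
\bibitem{GM} T.-E. Ghoul and N. Masmoudi, \emph{Minimal mass blowup solutions for the Patlak-Keller-Segel equation}, Comm. Pure Appl. Math. 71 (2018).
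\bibitem{H1} T. Hosono, \emph{Global existence for the fully parabolic Keller-Segel system with critical mass on the plane}, arXiv:2602.03768.
\bibitem{H2} T. Hosono, \emph{Boundedness of radial solutions to the parabolic-parabolic Keller-Segel system on the plane with subcritical mass}, arXiv:2610.28230.
\bibitem{LS} Y. Y. Li and I. Shafrir, \emph{Blow-up analysis for solutions of $-\Delta u=Ve^u$ in dimension two}, Indiana Univ. Math. J. 43 (1994).
\bibitem{MLL} X. Mao, M. Liu and Y. Li, \emph{Logarithmic energy-dissipation estimates for radial chemotaxis systems in critical dimensions}, arXiv:2611.37285.
\bibitem{M13} N. Mizoguchi, \emph{Global existence for the Cauchy problem of the parabolic-parabolic Keller-Segel system on the plane}, Calc. Var. Partial Differential Equations 48 (2013).
\bibitem{M20} N. Mizoguchi, \emph{Finite-time blowup in Cauchy problem of parabolic-parabolic chemotaxis system}, J. Math. Pures Appl. 136 (2020).
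\bibitem{Mo} J. Moser, \emph{A Harnack inequality for parabolic differential equations}, Comm. Pure Appl. Math. 17 (1964).
\bibitem{NSU} T. Nagai, R. Syukuinn and M. Umesako, \emph{Decay properties and asymptotic profiles of bounded solutions to a parabolic system of chemotaxis in $\R^n$}, Funkcial. Ekvac. 46 (2003).
\bibitem{N} J. Nash, \emph{Continuity of solutions of parabolic and elliptic equations}, Amer. J. Math. 80 (1958).
\bibitem{Ne} J. Ne\v cas, \emph{Sur les normes \'equivalentes dans $W^{(k)}_p(\Omega)$ et sur la coercivit\'e des formes formellement positives}, Presses de l'Universit\'e de Montr\'eal, 1966.
\bibitem{S} R. Schweyer, \emph{Stable blow-up dynamic for the parabolic-parabolic Patlak-Keller-Segel model}, arXiv:1403.4975.
\bibitem{W10} M. Winkler, \emph{Absence of collapse in a parabolic chemotaxis system with signal-dependent sensitivity}, Math. Nachr. 283 (2010).
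\bibitem{W13} M. Winkler, \emph{Finite-time blow-up in the higher-dimensional parabolic-parabolic Keller-Segel system}, J. Math. Pures Appl. 100 (2013).
\end{thebibliography}
\end{document}
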